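\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\N}{\mc N}
\newcommand{\R}{\mc R}
\newcommand{\E}{\mc E}
\newcommand{\K}{\mc K}
\newcommand{\cH}{\mc H}
\newcommand{\Z}{\mc Z}
\newcommand{\Y}{\mc Y}
\newcommand{\V}{\mathbb V}
\newcommand{\F}{\mathbb F}
\newcommand{\bt}{\mathbf t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\vol}{vol}
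\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}
\title{Fourier duality on unitary Rapoport--Zink spaces and arithmetic transfer at parahoric level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider unitary Rapoport--Zink spaces of signature $(n-1,1)$ for an unramified quadratic extension of $p$-adic fields. We first determine the Fourier transform of the intersection numbers of Kudla--Rapoport divisors with vertical curves and with CM curves. We then construct an explicit Jacquet--Rallis transfer for every parahoric subgroup. Our main result is a semi-Lie arithmetic transfer identity without correction terms at every parahoric level, including Iwahori level, and for every $p$. It contains the theorem of Luo--Mihatsch--Zhang, which is the case of maximal parahoric level and odd $p$. The proof is local.
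\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this article, we extend the arithmetic transfer theorem of Luo--Mihatsch--Zhang \cite{LMZ} to all parahoric levels and all residue characteristics. The main tool is a Fourier duality for intersection numbers on Rapoport--Zink (RZ) spaces. We begin with some background.

\medskip
W.~Zhang's approach \cite{Zh12} to the arithmetic Gan--Gross--Prasad conjecture compares intersection numbers on unitary RZ spaces with derivatives of orbital integrals. At hyperspecial level, the comparison is the arithmetic fundamental lemma (AFL), proved for odd $p$ in \cite{Zh21,MZ,ZZ}. Its analogues in bad reduction go back to Rapoport--Smithling--Zhang, see \cite{RSZ}. For the stabilizer of a vertex lattice, Z.~Zhang \cite{ZZ} formulated a semi-Lie identity and proved it over base fields unramified over $\mathbb Q_p$. It holds over all base fields with $p$ odd by \cite[Theorem 1.6]{LMZ}. All these proofs pass through Shimura varieties.

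Li--Rapoport--Zhang \cite{LRZ} study related conjectures for $\mathrm U(n)\times\mathrm U(n+1)$. At Iwahori level, Cho--He--Lee--Zhang \cite{CHLZ} have formulated a Kudla--Rapoport conjecture and proved it for $n=2$. We are not aware of a semi-Lie transfer identity beyond maximal parahoric level in the literature.

\subsection{Overview of results}
Let $F/F_0$ be an unramified quadratic extension of $p$-adic fields, with $p=2$ allowed, and let $q$ be the residue cardinality of $F_0$. A parahoric subgroup of a unitary group in $n$ variables is the stabilizer of a self-dual chain
\begin{equation}\label{eq:chain}
L_1\subseteq\dots\subseteq L_r\subseteq L_r^\vee\subseteq\dots\subseteq L_1^\vee\subseteq\pi^{-1}L_1 .
\end{equation}
Its type is $\bt=(t_1\geq\dots\geq t_r)$, where $t_i=[L_i^\vee:L_i]$ is the length of $L_i^\vee/L_i$. Let $\N^\bt$ be the RZ space of this level. We prove the following.

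\medskip\noindent (R1) The intersection numbers of a vertical curve with the $\Z$-divisors and with the $\Y$-divisors are Fourier transforms of each other, up to a constant. The same holds for CM curves once an explicit singular term is removed. There is no condition on the degree of the polarization or on the order that acts.

\medskip\noindent (R2) A signed count of lattice chains in $F_0^n$ is a transfer of the parahoric subgroup. This gives explicit test functions $f_i^\Z$ and $f_i^\Y$, attached to $L_i$ and $L_i^\vee$.

\medskip\noindent (R3) These functions satisfy arithmetic transfer.

\medskip
To state (R3), we intersect the graph of $g$ with the diagonal in the logarithmic self-product of $\N^\bt$, in the spirit of Kato--Saito \cite{KS}. Cutting with the Kudla--Rapoport divisors for $L_i$ and $L_i^\vee$ gives integers $\Int_i^\Z(g,u)$ and $\Int_i^\Y(g,u)$.

\begin{thm}[see Theorem \ref{thm:main}]\label{thm:intro}
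Let $\bt$ be any type and let $i\in\{1,r\}$. For all matching regular semi-simple elements $(\gamma,u_1,u_2)$ and $(g,u)$,
\begin{align*}
\partial\!\Orb((\gamma,u_1,u_2),f_i^\Z)&=-\Int_i^\Z(g,u)\log q,\\
\partial\!\Orb((\gamma,u_1,u_2),f_i^\Y)&=-(-1)^{t_i}\Int_i^\Y(g,u)\log q .
\end{align*}
\end{thm}

For $r=1$ and $p$ odd, this is \cite[Theorem 1.6]{LMZ}. We use neither that theorem nor the AFL. At every level, Theorem \ref{thm:intro} covers the divisors for $L_1$, $L_r$, $L_r^\vee$ and $L_1^\vee$. When $r\geq3$, we expect the same identities for $1<i<r$, but we do not prove them.

\subsection{Method}
We pass to a Lie algebra version and let $D(x,u)$ be the difference of the two sides. By (R1) and (R2), the differences for $L_r$ and $L_r^\vee$ are Fourier dual in $u$. For $r=1$, induction on $n$ applies to both of them, and the uncertainty principle finishes the proof as in the work of Beuzart-Plessis \cite{BP}. For $r>1$, induction applies only to $L_r^\vee$. It shows that $D(x,\cdot)$ is a spherical vector in a Weil representation.

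The remaining step is Theorem \ref{thm:vanishing}. It introduces a class of intersection problems that is stable under a descent in rank followed by a Fourier transform, and shows that a spherical difference in this class is zero.

The vertical case of (R1) extends the local modularity of \cite{LZ,ZZ}. Its linear algebra is that of toy shtukas, whose relation with the Fourier transform is due to Ding \cite{Di}. The CM case extends lifting formulas of Gross \cite{Gr} and Howard \cite{Ho}. The proof of (R2) adapts an idea of Kazhdan--Varshavsky \cite{KV}.

\subsection{Structure of the article}
Part 1 introduces the moduli spaces (\S\ref{s:RZ}) and proves (R1) (\S\ref{s:fourier}). Part 2 treats orbital integrals (\S\ref{s:orb}), the vanishing theorem (\S\ref{s:van}) and arithmetic transfer (\S\ref{s:AT}).

\part{Fourier duality}

\section{Rapoport--Zink spaces}\label{s:RZ}

Let $O=O_{F_0}$, with uniformizer $\pi$ and residue field $k$, and let $k_F$ be the residue field of $F$. We write $\breve O$ for the completed maximal unramified extension of $O_F$, $\F$ for its residue field, and $C$ for a completed algebraic closure of $\breve O[1/\pi]$, with $\val(\pi)=1$. Fix a character $\psi$ of $F_0$ of conductor $O$. Fourier transforms are taken for self-dual measures.

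We use Grothendieck--Messing theory and Faltings duality for formal $p$-divisible $O$-modules, see \cite{ACZ} and \cite[Appendix]{LMZ}. An $O_F$-action splits Lie algebras and crystals into a $0$-part, on which $O_F$ acts by the structure map, and a $1$-part.

\subsection{Parahoric level}
Let $\E$ be the principally polarized $O$-module of signature $(1,0)$ over $\breve O$. Let $W$ be an $F$-vector space of dimension $m$. A \emph{$W$-module} is a $p$-divisible $O$-module $Y$ with $O_F$-action of signature $(m-1,1)$, together with an $O_F$-linear framing by $W\otimes\E$ in the sense of \cite{RZ}. Each $u\in W$ is then a quasi-homomorphism $\E\to Y$. Unnamed maps between framed groups are those compatible with the framings. We write $\pi^{-1}Y$ for $Y$, framed so that $Y\to\pi^{-1}Y$ is multiplication by $\pi$. Put $\omega_Y=\Lie(Y)_1$.

If $W$ is hermitian, then $Y^\vee$ is again a $W$-module. We set $\vol(Y)=q^{-h/2}$, where $h$ is the $O$-height of the quasi-isogeny $Y\to Y^\vee$. Over $O_C$, we put $L_Y=\Hom_{O_F}(T\E,TY)$.

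Let $n\geq t_1\geq\dots\geq t_r\geq0$ have the same parity. Let $\V$ be hermitian of dimension $n\geq1$ with $\val(\det\V)\not\equiv t_1\bmod 2$. The formal scheme $\N^\bt=\N^\bt(\V)$ parametrizes $\V$-modules $X_1,\dots,X_r$ with $\vol(X_i)=q^{-t_i}$ for which
\[
X_1\to\dots\to X_r\to X_r^\vee\to\dots\to X_1^\vee\to\pi^{-1}X_1
\]
are isogenies. It is taken to be empty if $n=0$ or $t_1>n$. Extend this sequence to a periodic chain $(X_j)_{j\in\mathbb Z}$. Let $\omega_j=\omega_{X_j}$, and let $D_j$ be the $1$-part of the crystal of $X_j$.

Let $\mc A$ be the stack of $2r$ line bundles with sections, together with a trivialization of their tensor product that takes the product of the sections to $\pi$. The bundles $\omega_{j+1}\otimes\omega_j^{-1}$ define a map $\N^\bt\to\mc A$.

\begin{lem}\label{lem:logsmooth}
This map is formally smooth. Its relative tangent bundle is $\mc T=\Hom(D_\bullet,\omega_\bullet)/\mc O$, of rank $n-1$.
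\end{lem}
\begin{proof}
By duality, the $1$-parts of the Hodge filtrations determine the $0$-parts. So a deformation is a lift of the surjection of periodic chains $D_\bullet\to\omega_\bullet$. Locally, $D_\bullet$ is a sum of $n$ chains of rank one, each freely generated at one index \cite[Appendix to Chapter 3]{RZ}. Hence $D_\bullet$ is projective among periodic chains, and $\Hom(D_\bullet,\omega_\bullet)$ is locally free of rank $n$.
\end{proof}

The diagonal $\Delta$ and the graph $\Gamma_g$ of $g\in\mathrm U(\V)$ are sections of the projection $\N^\bt\times_{\mc A}\N^\bt\to\N^\bt$, hence regular immersions. Put
\begin{equation}\label{eq:CM}
\mathrm{CM}^{\mathbb L}(g)=\mc O_{\Gamma_g}\otimes^{\mathbb L}\mc O_\Delta .
\end{equation}
The intersection $\Gamma_g\cap\Delta$ is the locus where $g$ lifts to $X_\bullet$ and acts on all $\omega_j$ by the same scalar. For $r=1$, the space $\N^\bt\times_{\mc A}\N^\bt$ is the open part of the blow-up of \cite[\S8.2]{LMZ} on which the two pullbacks of the Kottwitz--Rapoport $\Z$-divisor agree. This part contains the strict transforms of all graphs, so \eqref{eq:CM} is the derived CM cycle of \cite{LMZ}.

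\subsection{Spaces of extensions}
Let $X'$ and $Y$ be framed $O$-modules with $O_F$-action over a base $S$. Let $\R(X',Y)$ be the functor of $O_F$-linear extensions $0\to Y\to Z\to X'\to0$ of $p$-divisible $O$-modules, together with a quasi-homomorphism $X'\to Z$ that splits the extension. The splitting frames $Z$. That $Y\to Z\to X'$ are homomorphisms is a closed condition on $Z$, and exactness is then an open condition. So $\R(X',Y)$ is locally closed in an RZ space over $S$.

It is an $O_F$-module functor, bifunctorial in $(X',Y)$. By Grothendieck--Messing theory, it is formally smooth over $S$ with tangent bundle $\Hom_{O_F}(\Fil X',\Lie Y)$. Restricting $\pi$ times the splitting to $X'[\pi]$ embeds its $\pi$-torsion into $\Hom(X'[\pi],Y[\pi])$ as a closed subspace.

A quasi-homomorphism $f:X'\to Y$ defines a section $s_f$, namely $Y\times X'$ framed so that $(f,1):X'\to Z$ is a homomorphism. This section is additive in $f$, and vanishes exactly where $f$ lifts. Duality gives isomorphisms $\R(X',Y)\cong\R(Y^\vee,X'^\vee)$, which we normalize to take $s_f$ to $s_{f^\vee}$.

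For a $W$-module $Y$, the zero section of $\R(\E,Y)$ is a Cartier divisor. Its pullback along $s_u$ is a pseudo-divisor $\Z_Y(u)$, whose line bundle restricts to $\omega_Y$ on $\Z_Y(u)$. We write $[\Z_Y(u)]$ for its Koszul complex. On $\N^\bt$, and for $u\neq0$, we obtain the Kudla--Rapoport divisors
\[
\Z_i(u)=\Z_{X_i}(u),\qquad \Y_i(u)=\Z_{X_i^\vee}(u).
\]
Their generic fibers are open in the preimage of a hyperplane under the \'etale period map to $\mathbb P^{n-1}$. Since $\N^\bt$ is regular and flat, they are Cartier divisors.

Let $\R_\bt\to\N^\bt$ parametrize points $Z_j\in\R(X_j,X_j)$ that form a periodic self-dual chain of isogenies, together with a chain map $\Lie(Z_\bullet)_1\to\omega_\bullet$ that is left inverse to the inclusion. This map is taken modulo scalar multiples of the projection $\Lie(Z_\bullet)_1\to\omega_\bullet$.

\begin{lem}\label{lem:Rt}
The space $\R_\bt$ is formally smooth over $\N^\bt$, and its zero section has normal bundle $\mc T$.
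\end{lem}
\begin{proof}
Fix a lift of $X_\bullet$ to a square-zero thickening. As in Lemma \ref{lem:logsmooth}, lifting $Z_\bullet$ and the left inverse amounts to lifting a chain map from the $1$-part of the crystal of $Z_\bullet$ to $\omega_\bullet$, with prescribed restriction to the subchain $D_\bullet$. The quotient chain $D_\bullet$ is projective. So lifts exist locally and form a torsor under $\Hom(D_\bullet,\omega_\bullet)$.
\end{proof}

A self-adjoint $x\in\End_F(\V)$ defines a section $s_x$ of $\R_\bt$, with the left inverse given by $Z_j=X_j\times X_j$. Let $\mathrm{CM}^{\mathbb L}(x)$ be the derived pullback of the zero section along $s_x$. It lives on the locus where $x$ lifts to $X_\bullet$ and acts on all $\omega_j$ by the same scalar. We compare such classes by the following standard lemma.

\begin{lem}\label{lem:cone}
Let $f:S\to P$ be a map of locally noetherian formal schemes, and let $P_0\subset P$ be a regular immersion with conormal bundle $\mc C$. Let $I$ be the ideal of $f^{-1}(P_0)$. Assume that $f^{-1}(P_0)$ is quasi-compact modulo a group that acts on all these data. Then, for $k_0\gg0$,
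\[
[\mathbb Lf^*\mc O_{P_0}]=\sum_{i+j\leq k_0}(-1)^i\,[\textstyle\bigwedge^if^*\mc C\otimes I^j/I^{j+1}]
\]
in the Grothendieck group of equivariant coherent sheaves on $f^{-1}(P_0)$.
\end{lem}
\begin{proof}
The $I$-adic filtration gives a canonical spectral sequence from the Koszul homology of the $\mathrm{Sym}(f^*\mc C)$-module $\bigoplus I^j/I^{j+1}$ to the homology of $\mathbb Lf^*\mc O_{P_0}$, see \cite[Chapters IV and V]{Se}. This Koszul homology is concentrated in bounded degrees.
\end{proof}

\section{Fourier transforms of intersection numbers}\label{s:fourier}

\subsection{Dual pairs}
Let $x$ be a self-adjoint endomorphism of a hermitian space $W$. Assume that $x$ is \emph{separable}, meaning that its characteristic polynomial is. Write $E=F_0[x]=\prod E_i$ and $W=\bigoplus W_i$, and put $E_F=E\otimes_{F_0}F$. The form on $W$ is the trace of an $E_F$-valued hermitian form $\langle\ ,\ \rangle$. A vector $u$ is \emph{regular} if it is cyclic for $x$, that is, if $\langle u,u\rangle\in E^\times$. The Fourier transform on $W$ is taken for $\psi(\tr_{F/F_0}(u,u'))$.

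Let $T\subset E_F^\times$ be the group of norm one, with its maximal compact subgroup of volume $1$. For $\varphi\in\mc S(W)$, the function $\Orb_T\varphi=\int_T\varphi(t\,\cdot)\,dt$ is locally constant on the regular set and locally integrable on $W$. Let $\mc O(W)$ be the space of these functions. We view it as a space of distributions, so that $\Orb_T$ commutes with the Fourier transform and with the Weil representation of $\mathrm{SL}_2(E)$.

\begin{lem}\label{lem:uncertainty}
Let $0\neq D\in\mc O(W)$ and $a\in E$. Assume that $(au,u)\in O$ on the support of $D$, and that $(u,u)\in O$ on the support of $\wh D$. Then $a$ is integral over $O$.
\end{lem}
\begin{proof}
The stabilizer of $D$ in $\mathrm{SL}_2(E)$ is open and contains $h=\left(\begin{smallmatrix}1&a\\&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&\\1&1\end{smallmatrix}\right)$. Suppose that $a$ is not integral in $E_i$. Then $h$ and $h^{-1}$ contract two opposite unipotent subgroups of $\mathrm{SL}_2(E_i)$. These lie in the stabilizer, so $\mathrm{SL}_2(E_i)$ fixes $D$. Thus the $i$-th component of $\langle u,u\rangle$ vanishes on the support of $D$, which forces $D=0$.
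\end{proof}

Call $i$ \emph{inert} if $E_{i,F}$ is a field, and \emph{split} otherwise. Let $e_i$, $f_i$ and $d_i$ be the ramification index, residue degree and different exponent of $E_i/F_0$, and put $Q=q^{f_i}$. For inert $i$, let $W_i'$ be the other hermitian $E_{i,F}$-line and put $W^{(i)}=W_i'\oplus W_i^\perp$. Define lattices $W_{i,j}\subset W_i$ and $W'_{i,j}\subset W_i'$ by the condition $\val_{E_i}\langle u,u\rangle+d_i\geq j$. Their duals are $W_{i,-1-j}$ and $W'_{i,-1-j}$, and the product of their volumes is $Q^{-2j-1}$. Hence the operators $A_{i,j}:\mc S(W^{(i)})\to\mc S(W)$,
\[
A_{i,j}\varphi(u_i,u')=\frac{Q^{j+1}}{Q+1}\,1_{W_{i,j}}(u_i)\int_{W'_{i,j}}\varphi(v,u')\,dv,
\]
satisfy
\begin{equation}\label{eq:Aj}
\wh{A_{i,j}\varphi}=A_{i,-1-j}\wh\varphi .
\end{equation}
Put $B_i=f_i\sum_{j\geq0}A_{i,j}$. This sum is finite at each regular vector.

\begin{defn}
Two functions $(G,G^\vee)$ on the regular set of $W$ form a \emph{dual pair} with \emph{singular parts} $\varphi_i\in\mc S(W^{(i)})$ if, for some $\delta\in\mc S(W)$,
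\[
G=\sum_{i\text{ inert}}B_i\varphi_i+\delta,\qquad G^\vee=\sum_{i\text{ inert}}B_i\wh\varphi_i-\wh\delta .
\]
We then call $(\Orb_TG,\Orb_TG^\vee)$ a \emph{periodic dual pair} with singular parts $\Orb_T\varphi_i$. We use the same terms when $W$ has an additional orthogonal summand on which $T$ acts trivially.
\end{defn}

By \eqref{eq:Aj}, for each integer $c$,
\begin{equation}\label{eq:model}
\Big(f_i\sum_{j\geq c}A_{i,j}\varphi,\ f_i\sum_{j\geq-c}A_{i,j}\wh\varphi\Big)\quad\text{is a dual pair with singular part }\varphi .
\end{equation}

\subsection{Vertical curves}
Let $Y$ be a $W$-module over a perfect field $\kappa\supseteq\F$, with Dieudonn\'e module $D$. The framing identifies $\fb=D_1$ and $\fa=VD_0$ with lattices in $W\otimes_{O_F}W_O(\kappa)$. Let $\tau=1\otimes\sigma^2$. Then $\fa$ and $\tau\fa$ have colength one in $\fb$. Under the hermitian pairing, the lattices of $Y^\vee$ are
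\begin{equation}\label{eq:duallattices}
\fb(Y^\vee)=(\sigma\fa)^\perp,\qquad \sigma\fa(Y^\vee)=\fb^\perp .
\end{equation}
Comparing indices gives $\vol(\fa)=q^{-1}\vol(Y)$, where length one counts as a factor $q^2$.

Let $\Lambda_0(Y)=W\cap\fa$ be the lattice of those $u$ that lift. Let $\Lambda^+(Y)\subset W$ be the smallest lattice whose span contains $\fb$. Then
\begin{equation}\label{eq:Lambda}
\Lambda_0(Y)\subsetneq\Lambda^+(Y)=\Lambda_0(Y^\vee)^\vee .
\end{equation}

\begin{lem}\label{lem:cyclic}
(1) The quotient $\ov\Lambda=\Lambda^+/\Lambda_0$ is killed by $\pi$. There is a basis $\ell,\tau\ell,\dots,\tau^{h-1}\ell$ of $\ov\Lambda\otimes\kappa$ whose first $d$ and $d+1$ vectors span the images of $\fa$ and $\fb$, for some $d$.

(2) If $\kappa=\F$, there is a map $\mathbb A^1_\F\to\R(\E,Y)$ whose image contains all $s_u$ with $u\in\Lambda^+$.
\end{lem}
\begin{proof}
(1) The lattices $\fa\cap\tau^{-1}\fa\cap\dots\cap\tau^{-j}\fa$ decrease by length one until they become $\tau$-stable, and they then equal the span of $\Lambda_0$. Let $\ell$ generate the last non-zero step, or $\fb/\fa$ if there is none. Modulo $\Lambda_0$, the vectors $\tau^j\ell$ successively generate $\fa$, $\fb$ and the span of $\Lambda^+$. All of them are killed by $\pi$.

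(2) Over a perfect ring, an extension with a quasi-splitting is obtained by adjoining one generator in each graded piece of the Dieudonn\'e module. Such extensions correspond to vectors $w$ modulo $\fa$ with $\tau w-w\in\fb$, and $s_u$ corresponds to $u$. Write $w=\sum_{j=d}^{h-1}c_j\tau^j\ell$ and $\tau^h\ell=\sum a_j\tau^j\ell$. The condition reads $c_j=c_{j-1}^{q^2}+a_jc_{h-1}^{q^2}$ for $d<j<h$. Its solutions form the perfection of an affine line with coordinate $c_{h-1}$. The resulting map to $\R(\E,Y)$ descends to a finite level of the perfection.
\end{proof}

\begin{prop}\label{prop:vertical}
Let $Y$ be a $W$-module over a smooth connected projective curve $S/\F$. Put $G(u)=\deg\Z_Y(u)$ and $G'(u)=\deg\Z_{Y^\vee}(u)$. Then $G\in\mc S(W)$ and $\wh G=-\vol(Y)\,G'$.
\end{prop}
\begin{proof}
Form $\Lambda_0$, $\Lambda^+$ and $\ell$ at the generic point. After a purely inseparable base change, $\ell$ is defined over the function field. We have isogenies $\Lambda_0\otimes\E\to Y\to\Lambda^+\otimes\E$ over $S$. The $1$-parts of the Hodge filtration and of the crystal of $Y$ map to $\ov\Lambda\otimes\mc O_S$ with constant ranks $d$ and $d+1$. Denote the image subbundles by $\fa\subset\fb$. Then $\fb/\fa=\omega_Y$.

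The function $G$ vanishes outside $\Lambda^+$ and equals $\deg\fb-\deg\fa$ on $\Lambda_0$. For the remaining $u$, the divisor $\Z_Y(u)$ is the zero scheme of $u$ in $(\ov\Lambda\otimes\mc O_S)/\fa$. Indeed, this holds on points, and on each successive thickening the obstruction in $\omega_Y=\fb/\fa$ is the class of $u$.

Similarly, $G'$ is a function on $\Lambda_0^\vee/\Lambda^{+\vee}$, which is the space of linear forms $\lambda$ on $\ov\Lambda$. In this proof, write $Q=q^2$. By \eqref{eq:duallattices}, $qG'(\lambda)$ is the degree of the zero scheme of $\lambda|_\fb$ if $\lambda\neq0$, and $qG'(0)=Q\deg\fa-\deg\fb$.

At a point $c\in S$, choose a basis of $\ov\Lambda$ in which the coordinates of $\ell$ are $k_F$-orthogonal for $\mathrm{ord}_c$, with orders $\nu_1\leq\dots\leq\nu_h$. Let $U_j$ be the span of the first $j$ basis vectors. The coordinates of $\ell\wedge\dots\wedge\tau^{j-1}\ell$ are Moore determinants, and the one indexed by $i_1<\dots<i_j$ has order $\sum_sQ^{j-s}\nu_{i_s}$. In particular,
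\[
\deg\fa=\sum_c\sum_{s\leq d}Q^{d-s}\nu_s,\qquad \deg\fb=\sum_c\sum_{s\leq d+1}Q^{d+1-s}\nu_s .
\]
A change of basis that preserves the flag $U_\bullet$ makes a given $u$ a basis vector, or a given $\lambda$ a coordinate. The local multiplicity is then read off from the minors that omit, respectively contain, the corresponding index. We obtain, including the values at $0$,
\begin{align*}
G&=\sum_c\Big(Q^d\nu_1\,1_{\{0\}}+\sum_{j=1}^dQ^{d-j}(\nu_{j+1}-\nu_j)1_{U_j}\Big),\\
qG'&=\sum_c\Big(\sum_{j=d+1}^{h-1}(\nu_{j+1}-\nu_j)1_{U_j^\perp}-\nu_h1_{\{0\}}\Big).
\end{align*}
Now $\wh{1_{U_j}}=\vol(\Lambda_0)Q^j1_{U_j^\perp}$ and $\vol(\Lambda_0)Q^d=q^{-1}\vol(Y)$. Hence
\[
q\big(\vol(Y)^{-1}\wh G+G'\big)=\sum_c\Big(\nu_1+\sum_{j=1}^{h-1}(\nu_{j+1}-\nu_j)1_{U_j^\perp}-\nu_h1_{\{0\}}\Big).
\]
This vanishes at $0$. At $\lambda\neq0$, it equals $\sum_c\mathrm{ord}_c\lambda(\ell)=0$.
\end{proof}

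\subsection{CM curves}
Let $K$ be a finite extension of $\breve O[1/\pi]$ and let $i$ be inert. Let $Y_i$ be a $W_i$-module over $O_K$ to which the action of $O_{E_{i,F}}$ and a multiple of $Y_i\to Y_i^\vee$ lift. Let $Y$ be a $W$-module over $O_K$ that is isogenous to $Y_i\times(\Lambda\otimes\E)$, where $\Lambda\subset W_i^\perp$ is a lattice. Then $L=L_Y$ is a lattice in the hermitian space $V_i\oplus W_i^\perp$, where $V_i=L_{Y_i}\otimes F$. We have $L_{Y^\vee}=L^\vee$ and $\vol(Y)=\vol(L)$. Let $G_Y(u)$ be the valuation of an equation of $\Z_Y(u)$.

\begin{prop}\label{prop:CM}
We have $V_i\cong W_i'$, and $(G_Y,\vol(Y)G_{Y^\vee})$ is a dual pair whose only singular part is $\varphi_i=[E_i:F_0]^{-1}1_L$.
\end{prop}
\begin{proof}
\emph{Step 1: A one-dimensional group.} Let $\iota:E_{i,F}\to C$ describe the action on $\omega_{Y_i}$. Because of the polarization, $\ov\iota$ does not occur in $\Lie Y_i\otimes C$. Let $\mc{LT}$ be the Lubin--Tate group for $\iota$ with $[\varpi](X)=\varpi X+X^{Q^2}$, where $\varpi$ is a uniformizer of $E_i$. By \cite[Theorem B]{SW}, $p$-divisible groups over $O_C$ are equivalent to their Hodge--Tate pairs $(T,\ \Lie\otimes C\subset T\otimes C(-1))$. So there is a homomorphism $\mc{LT}\to Y_i$ that is bijective on Tate modules. It identifies the generic fiber of $\mc{LT}$ with $\log^{-1}(\omega_{Y_i}\otimes C)$, because both are \'etale over this line with the same kernel.

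Let $H$ be the group of $O_C$-points of the universal cover of $\mc{LT}$. It is the maximal ideal of the tilt of $O_C$, so it carries a valuation $\nu$ with $\nu(\varpi h)=Q^2\nu(h)$. Fix a generator $\epsilon$ of $T\E$. Evaluation at $\epsilon$ embeds $V_i$ and $W_i$ into $H$, because universal covers depend only on the reduction modulo $\pi$. Here $V_i$ is the kernel of the $\iota$-component of the quasi-logarithm \cite[\S3.2]{SW}.

The quasi-logarithm of $\epsilon$ has no component at the structure embedding of $F$, which is $\ov\iota|_F$. The $\ov\iota$-components of the crystals of $\mc{LT}$ and $Y_i$ over $C$ agree, both being $(T\otimes C)_{\ov\iota}$. So $W_i$ lies in the kernel of the $\ov\iota$-component of the quasi-logarithm. This kernel is $\Pi V_i$, where $\Pi(X)=X^Q$ is the conjugate-linear Frobenius endomorphism of the reduction of $\mc{LT}$. Thus $W_i=\Pi V_i$. It follows that the values of $\nu$ on $V_i\oplus W_i$ form a geometric progression of ratio $Q$, attained alternately on $V_i$ and on $W_i$.

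For $Y$, the group $\log^{-1}(\omega_Y\otimes C)$ has points $(H\oplus W_i^\perp)/L$. Its identity component is an open disc isogenous to $\mc{LT}$. The norm of the coordinate of $\mc{LT}$ is a coordinate $X_L$ on this disc, and it satisfies
\begin{equation}\label{eq:norm}
\val X_L(h)=c\int_{L\cap V_i}\nu(h+v)\,dv\qquad(h\in H\setminus L)
\end{equation}
for a constant $c>0$.

\emph{Step 2: The disc of extensions.} For an extension $Z$ with quasi-splitting $s$, the element $s(\epsilon)$ of the universal cover of $Z$ projects to a point of $Y\subset Z$. This defines a homomorphism $\beta:\R(\E,Y)_{O_C}\to Y_{O_C}$, which takes $s_u$ to the class of $-u$. By functoriality of the quasi-logarithm, its image lies in $\log^{-1}(\omega_Y\otimes C)$.

The map $\beta$ is injective on $O_C$-points. Indeed, suppose that $s(\epsilon)\in TZ$. Then $s$ respects the Hodge filtrations, since $T\E$ spans $\Fil\E\otimes C$. So a multiple of $s$ lifts, and $s$ itself lifts because it is integral on Tate modules.

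The residue disc of $\R(\E,Y)$ at zero therefore maps isomorphically onto a disc $\{\val X_L>\rho\}$. Hence $G_Y(u)=\val X_L(u)-\rho$ if $u$ lies in this disc, and $G_Y(u)=0$ otherwise. By \eqref{eq:norm}, the disc is the image of a ball $\{\nu>\nu_0\}\subset H$, and
\begin{equation}\label{eq:green}
G_Y(u_i,u')=c\int_{\nu_0}^\infty\vol\{v\in V_i\mid(v,u')\in L,\ \nu(u_i-v)>y\}\,dy .
\end{equation}
Form $\Lambda_0$ and $\Lambda^+$ for the special fiber of $Y$. We claim that
\begin{equation}\label{eq:balls}
\Lambda_0=W\cap(L+\{\nu>\nu_0\}),\qquad \Lambda^+\subseteq W\cap(L+\{\nu\geq\nu_0\}).
\end{equation}
The equality is clear. For the inclusion, use formal smoothness to lift the map of Lemma \ref{lem:cyclic}\,(2) to $\Spf O_C\langle z\rangle$. The pullback of $X_L\circ\beta$ has valuation $>\rho$ on one residue disc, hence valuation $\geq\rho$ everywhere. The image of the lift meets the residue disc of each $s_u$ with $u\in\Lambda^+$, which proves the claim.

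\emph{Step 3: Balls and the hermitian form.} We apply \eqref{eq:balls} to an auxiliary $Y$. Take $W_i^\perp=V_i$ with the negative form and
\[
L=\{(v,v')\in L'\times L'\mid v-v'\in L'^\vee\},
\]
where $L'\subset V_i$ is a large $O_{E_{i,F}}$-lattice. Then $L$ is self-dual, so $\Lambda_0\subsetneq\Lambda_0^\vee=\Lambda^+$. For a ball $\mathfrak B\subset H$,
\[
W\cap(L+\mathfrak B)=(W_i\cap\mathfrak B)\oplus\big((L'\cap\mathfrak B)+L'^\vee\big).
\]
Passing from the open to the closed ball of radius $\nu_0$ changes at most one summand, and multiplies it by $\varpi^{-1}$. So one summand of $\Lambda_0$ is self-dual and the other is $\varpi$ times its dual. As $L'$ is large, the second summand is $V_i\cap\mathfrak B$.

Hence $V_i\not\cong W_i$, and $W'_{i,0}\oplus W_{i,0}$ is cut out by a ball. By Step 1, the balls cut out exactly the lattices $W'_{i,j}\oplus W_{i,j}$. Rescale $\nu$ so that this lattice is $\{\nu\geq Q^j\}$.

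\emph{Step 4: Conclusion.} Return to the given $Y$. By \eqref{eq:Lambda} and \eqref{eq:balls}, $\nu_0=Q^{j_0-1}$ for an integer $j_0$. Then \eqref{eq:green} is a constant multiple of $\sum_{j\geq j_0}A_{i,j}1_L$. The constant is $e_i^{-1}$, because $G_Y(\pi u_i)=G_Y(u_i)+1$ for small $u_i$.

Let $j_0'$ be the corresponding integer for $Y^\vee$. The function $A_{i,j}1_L$ is a multiple of the indicator function of a lattice $\Lambda_j(L)$, and $\Lambda_j(L)^\vee=\Lambda_{-1-j}(L^\vee)$ by \eqref{eq:Aj}. Dualizing \eqref{eq:Lambda} and \eqref{eq:balls} gives
\[
\Lambda_{-j_0}(L^\vee)\subseteq\Lambda_{j_0'}(L^\vee)\subsetneq\Lambda_{-j_0-1}(L^\vee).
\]
We also have $\Lambda_{j_0'}(L^\vee)\subsetneq\Lambda_{j_0'-1}(L^\vee)$. Thus $j_0'=-j_0$, and \eqref{eq:model} finishes the proof.
\end{proof}

\subsection{Fixed loci}
Let $\N=\N^{(b)}(\V)$ be of vertex level, with universal object $X$. For separable $x$, let $\Z(x)\subset\N$ be the locus where $x$ lifts. Let $\Gamma\subset T$ be a discrete, cocompact, torsion-free subgroup.

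\begin{lem}\label{lem:fixed}
The formal scheme $\Z(x)$ is $\pi$-adic and quasi-compact modulo $\Gamma$. Its generic fiber is reduced and discrete. Each of its points is of the form considered in Proposition \ref{prop:CM}, for an embedding of an inert $E_i$ into $C$. For a given embedding, $z\mapsto L_{X_z}$ is a bijection from these points to the $x$-stable vertex lattices of type $b$ in $\V^{(i)}$.
\end{lem}
\begin{proof}
Consider a map $\Spf\F[[z]]\to\Z(x)$. Each field factor of $E_F$ cuts out an isocrystal of rank one over that field, so the Newton polygon over $\mathrm{Spec}\,\F[[z]]$ is constant. An isoclinic $p$-divisible group over $\F[[z]]$ is isogenous to a constant one \cite[\S3]{OZ}. So the map factors through the reduced locus. This shows that the special fiber of $\Z(x)$ is a scheme.

At an $\F$-point, $\Lambda_0=\Lambda_0(X)$ is $x$-stable, and $\pi^2\Lambda_0^\vee\subseteq\Lambda_0\subseteq\Lambda_0^\vee$ by \eqref{eq:Lambda} and Lemma \ref{lem:cyclic}. There are finitely many $\Gamma$-orbits of such lattices. The locus where a given lattice lifts is projective, which gives quasi-compactness.

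The generic fiber is open in the preimage of the reduced set of eigenlines of $x$ under the period map. Eigenlines correspond to embeddings $E\to C$. A split factor cannot carry $\omega_X$: it gives two mutually dual supersingular factors of $X$, whose Lie algebras have $1$-parts of equal rank. For an inert factor, the required group $Y_i$ exists by \cite[Theorem B]{SW}. The fiber of the period map is then the set of vertex lattices of type $b$ in the rational Tate module, which is $\V^{(i)}$ by Proposition \ref{prop:CM}.
\end{proof}

Let $S\to\Z(x)$ be proper and $T$-equivariant, with \'etale generic fiber. Let $W$ be $\V$ or $\V\oplus Fe$, where $(e,e)=1$. Let $Y$ be an equivariant $W$-module on $S$ of constant volume that is isogenous to $X$, respectively to $X\times\E$. Choose a polynomial $\theta_Y$ in $\omega_Y^{-1}$ and $\omega_{Y^\vee}^{-1}$ with rational coefficients such that
\[
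\mathrm{ch}(\theta_Y)\equiv\mathrm{td}(\omega_{Y^\vee})/\mathrm{td}(\omega_Y)\quad\text{in degrees}\leq\dim S_{\mathrm{red}} .
\]

\begin{thm}\label{thm:duality}
Let $\mc F$ be a linear combination of $T$-equivariant coherent sheaves on $S$. Then
\[
G(u)=\chi\big(\mc F\otimes[\Z_Y(u)]\big),\qquad G^\vee(u)=\vol(Y)\,\chi\big(\mc F\otimes\theta_Y\otimes[\Z_{Y^\vee}(u)]\big)
\]
form a periodic dual pair. Its $i$-th singular part is $[E_i:F_0]^{-1}\sum_z\mathrm{rk}_z(\mc F)1_{L_{Y_z}}$, where $z$ runs over the points of $S(O_C)$ that belong to $E_i$. If $\mc F$ is $\Gamma$-equivariantly equivalent to a combination of sheaves with support of dimension $\leq1$, then $\theta_Y$ may be omitted.
\end{thm}
\begin{proof}
The group $\Gamma$ acts freely on the set of integral closed formal subschemes of $S$. By d\'evissage, $\mc F=\sum_{\gamma\in\Gamma}\gamma_*\mc F_0$, where $\mc F_0$ is a finite combination of horizontal curves $\Spf O_K$ and of sheaves on proper $\F$-schemes. Since $G$ and $G^\vee$ are $T$-invariant, it suffices to show that $\mc F_0$ gives a dual pair.

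For horizontal curves, this is Proposition \ref{prop:CM}. For a sheaf on a proper $\F$-scheme, Riemann--Roch \cite[Theorem 18.3]{Fu} expresses the two Euler characteristics as the degrees of $\Z_Y(u)$ and $\Z_{Y^\vee}(u)$ on the same $1$-cycle. That cycle is the one-dimensional part of the Riemann--Roch class of the sheaf divided by $\mathrm{td}(\omega_Y)$. Now apply Proposition \ref{prop:vertical}. The last statement holds because $\theta_Y$ has rank one.
\end{proof}

\part{Arithmetic transfer}

\section{Orbital integrals}\label{s:orb}

\subsection{Lattice sums}\label{ss:sums}
Let $W$ be hermitian of dimension $n$ and let $V_0=F_0^n$. A pair $(x,u)$, with $x\in\End_F(W)$ self-adjoint, is \emph{regular} if $u$ is cyclic for $x$. It matches a triple $(x,u_1,u_2)\in\End(V_0)\times V_0\times V_0^*$, unique up to conjugacy, with the same characteristic polynomial and with $u_2x^ju_1=(x^ju,u)$. Put $R=O[x]$.

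A \emph{chain of type $\bt$} in $V_0$ is a sequence of $O$-lattices
\[
M_1\subseteq\dots\subseteq M_r\subseteq M_r'\subseteq\dots\subseteq M_1'\subseteq\pi^{-1}M_1,\qquad[M_i':M_i]=t_i .
\]
The indices $[M_{i+1}:M_i]$ are not prescribed. The \emph{sign} of the chain is $\varepsilon(M_\bullet)=(-1)^{[M_r:M_1]}$. Summing over $R$-stable chains, we put
\begin{equation}\label{eq:sums}
\begin{aligned}
O_i^\Z(s)&=\sum_{u_1\in M_i,\ u_2\in M_i'^*}\varepsilon(M_\bullet)\,(-q^s)^{[M_i:Ru_1]},\\
O_i^\Y(s)&=\sum_{u_1\in M_i',\ u_2\in M_i^*}\varepsilon(M_\bullet)\,(-q^s)^{[M_i':Ru_1]} .
\end{aligned}
\end{equation}
More generally, fix a chain of type $(b)$. Let $\Phi'$ be a Schwartz function on $\End(V_0)\times V_0\times V_0^*$ that is invariant under the stabilizer of this chain and supported on those $x$ that preserve it. Write $\Phi'_{M,M'}$ for its translate to a chain $M\subseteq M'$, and put
\[
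O(\Phi',s)=\sum_{M\subseteq M'}(-q^s)^{[M:Ru_1]}\,\Phi'_{M,M'}(x,u_1,u_2).
\]
These sums are locally constant functions of regular $(x,u)$. We write $\partial O$ for the derivative at $s=0$ divided by $\log q$. We will use two operations.

\smallskip\noindent\emph{Duality.} Multiply the hermitian form and $u_2$ by $\pi$, and replace each $(M_i,M_i')$ by $(M_i',\pi^{-1}M_i)$. This replaces $\bt$ by $(n-t_r,\dots,n-t_1)$ and preserves signs. It turns $O_i^\Y$ into $O_{r+1-i}^\Z$, and $O_i^\Z$ at $\pi u$ into $O^\Y_{r+1-i}$ at $u$. Replacing $L_i$ by $L_i^\vee$, or $X_i$ by $X_i^\vee$, has the same effect on self-dual chains and on $\N^\bt$.

\smallskip\noindent\emph{Descent.} Let $U\subset W$ be a unimodular lattice of rank $l\geq1$ and put $W^\flat=U^\perp$. Let $x_0\in\End(U)$ be self-adjoint, and let $u\in U$ be such that $u,x_0u,\dots,x_0^{l-1}u$ is a basis. Let $u^*$ be the last vector of the dual basis. For $x^\flat\in\End(W^\flat)$ self-adjoint and $v\in W^\flat$, put
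\begin{equation}\label{eq:descent}
x=x_0+x^\flat+(\,\cdot\,,u^*)v+(\,\cdot\,,v)u^* .
\end{equation}
Then $(x,u)$ is regular if and only if $(x^\flat,v)$ is. Every integral $x$-stable lattice containing $u$ has $U$ as an orthogonal summand. In the same way, every $x$-stable lattice $M\subset V_0$ with $u_1\in M$ and $u_2\in M^*$ is the sum of the span of $u_1,\dots,x^{l-1}u_1$ and a lattice $M^\flat$ in the common kernel of $u_2,\dots,u_2x^{l-1}$. The index $[M:Ru_1]$ does not change. For $l=1$, we obtain
\begin{equation}\label{eq:descentO}
O_1^\Z(s)(x,u)=O_1^\Z(s)(x^\flat,v).
\end{equation}

\subsection{Fourier transforms}
Let $\wh\Phi'$ be the Fourier transform in $(u_1,u_2)$ for the quadratic form $u_2u_1$. Put $\gamma(W)=(-1)^{\val\det W}$. Fix a separable $x$, and let $W$ vary over the hermitian $E_F$-modules of rank one.

\begin{prop}\label{prop:analytic}
(1) The function $O(\Phi',0)$ on $W$ lies in $\mc O(W)$. Its Fourier transform is $\gamma(W)O(\wh\Phi',0)$.

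(2) Assume that $O(\Phi',0)$ vanishes on $W$. Let $(G,G^\vee)$ be a periodic dual pair on $W$ whose singular parts are the functions $O(\Phi',0)$ on the $W^{(i)}$. Then $D=G+\partial O(\Phi')$ lies in $\mc O(W)$, and
\[
\wh D=-\big(G^\vee-\gamma(W)\,\partial O(\wh\Phi')\big).
\]
\end{prop}
\begin{proof}
Identify $V_0$ with $E$, and $V_0^*$ with $E$ by the trace, so that $\xi=u_1u_2=\langle u,u\rangle$. There are finitely many $E^\times$-orbits of $x$-stable chains. So $|\xi|^{s/2}O(\Phi',s)$ is a finite sum of terms $q^{js}\prod_iO_i(\varphi_i',s)$, compatibly with Fourier transforms. Here $\varphi_i'\in\mc S(E_i^2)$ and
\[
O_i(\varphi',s)=|\xi_i|^{s/2}\int_{E_i^\times}\varphi'(h^{-1},h\xi_i)\,\eta_i(h)|h|^s\,dh,
\]
where $\eta_i$ is the character of $E_{i,F}/E_i$ and the units have volume $1$. It suffices to consider $\varphi'=1_{\fp^a\times\fp^{a'}}$, where $\fp$ is the maximal ideal of $O_{E_i}$, and the functions $\chi(u_1u_2)1_{\val_{E_i}(u_1)=a,\,\val_{E_i}(u_2)=a'}$ with $\chi$ ramified. Up to scalars, the Fourier transform preserves both families and the integer $a-a'$.

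First let $s=0$. For split $i$, we have $W_i=E_i^2$ and $O_i(\varphi',0)$ is the orbital integral of $\varphi'$. For inert $i$, it is a Schwartz function on each hermitian line. By the rank one case of \cite[Theorem 4.17]{Zh14}, this operation commutes with the Fourier transform up to a constant that depends only on the line.

To find the constant, let $\mathbf e_c$ be the indicator function of the set where $\val_{E_i}\xi_i+d_i\in c+2\mathbb Z_{\geq0}$. This is a lattice in one of the two lines, and $\wh{\mathbf e}_c=Q^{-c}\mathbf e_{-c}$. With $N=\val_{E_i}\xi_i$, we have
\begin{equation}\label{eq:rankone}
O_i(1_{\fp^a\times\fp^{a'}},s)=\sum_{j=a}^{N-a'}(-1)^jQ^{s(j-N/2)} .
\end{equation}
At $s=0$, this is $(-1)^a\mathbf e_c$ with $c=a+a'+d_i$. The Fourier transform replaces $(a,a')$ by $(-a'-d_i,-a-d_i)$ and multiplies by $Q^{-c}$. So the constant is $(-1)^c$, which is $\gamma$ of the line. This proves (1).

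Now consider derivatives on $W_i$. With one exception, the derivative of $O_i(\varphi',s)$ at $0$ is $\frac12(a-a')\log Q\cdot O_i(\varphi',0)$, which transforms as in (1). The exception is \eqref{eq:rankone} when $\mathbf e_c$ lives on $W_i'$. In that case,
\[
-\partial O_i=(-1)^af_i\,(\mathbf e_{c+1}+\mathbf e_{c+3}+\cdots)=(-1)^af_i\sum_{j\geq c}A_{i,j}\mathbf e_c .
\]
Note that $\gamma(W_i')=-\gamma(W_i)$. By \eqref{eq:model} and the Leibniz rule, $(-\partial O(\Phi'),\gamma(W)\partial O(\wh\Phi'))$ is a periodic dual pair with the same singular parts as $(G,G^\vee)$. The factor $|\xi|^{s/2}$ does not contribute, because the values at $s=0$ vanish. Since the $B_i$ commute with $T$, subtracting the two pairs proves (2).
\end{proof}

\subsection{Transfer}
Let $L$ be a vertex lattice of type $b$. Then $\ov L=L/\pi L^\vee$ is a hermitian $k_F$-space of dimension $a=n-b$. For a $\mathrm U(\ov L)$-invariant function $\Phi$ on $\mathrm{Herm}(\ov L)\times\ov L$, put
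\[
\Orb(\Phi)(x,u)=\sum_L\Phi(\ov x,\ov u).
\]
The sum is over the $x$-stable vertex lattices of type $b$ that contain $u$. It is empty on one of the two hermitian spaces.

For a chain of type $(b)$, put $\ov M=M/\pi M'$. A $\mathrm{GL}(\ov M)$-invariant function $\Phi'$ on $\End(\ov M)\times\ov M\times\ov M^*$ inflates to a function supported on $(\End M\cap\End M')\times M\times M'^*$. We call $\Phi'$ a \emph{transfer} of $\Phi$ if $O(\Phi',0)=\Orb(\Phi)$ on both hermitian spaces.

Let $b=t_r$. Let $\kappa(\xi)$ be the number of $\xi$-stable isotropic flags in $\ov L$ that complete $L=L_r$ to a chain \eqref{eq:chain} of type $\bt$. Let $\kappa'(\xi)$ be the sum of the signs of the $\xi$-stable flags in $\ov M$ that complete $M_r\subseteq M_r'$ to a chain of type $\bt$. Then
\begin{equation}\label{eq:kappa}
O(\kappa'\otimes1,s)=O_r^\Z(s),\qquad O(\wh{\kappa'\otimes1},s)=(-q^{1+s})^{-b}O_r^\Y(s).
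\end{equation}

We recall some Springer theory, valid for $\mathfrak{gl}_a$ in all characteristics. Let $\mathfrak g$ be one of the two $k$-forms $\mathrm{Herm}(\ov L)$ and $\End(\ov M)$. Both map to the space $\mathfrak c$ of characteristic polynomials. For a conjugacy class $w$ of $S_a$, let $z_w$ be the order of its centralizer. Let $\mathfrak t_w$ be the \'etale $k$-algebra of type $w$, viewed as an affine space. Let $K_w$ be the trace function of the intersection complex of $\mathfrak g\times_{\mathfrak c}\mathfrak t_w$, normalized to be $1$ on the smooth locus. Put $R_w(\phi)=\sum_tK_w(\cdot,t)\phi(t)$.

The partial Grothendieck--Springer maps are small. So the number of rational $\xi$-stable flags of a given type is
\begin{equation}\label{eq:springer}
\sum_wz_w^{-1}\,\vartheta(w)\,R_w(1)(\xi),
\end{equation}
where $\vartheta(w)$ is the count that a regular semi-simple element gives when Frobenius permutes its eigenvalues by $w$.

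For $\kappa$, the number $\vartheta(w)$ counts distributions of the cycles of $w$ to the middle block and to $r-1$ pairs of dual blocks, of total sizes $t_i-t_{i+1}$. An even cycle enters a pair in two ways, and an odd cycle cannot enter. For $\kappa'$, a cycle of length $j$ enters a pair with total weight $1+(-1)^j$. Thus $\kappa$ and $\kappa'$ have the same coefficients in \eqref{eq:springer}. We also see that $\kappa'=0$ for a sequence $\bt$ of mixed parity. The same holds for the signed count of flags in $M_1'/M_1$.

Suppose that $R=R'\times R''$. Then all chains decompose. Hence, for $i\in\{1,r\}$ and $?\in\{\Z,\Y\}$,
\begin{equation}\label{eq:product}
O^?_{i,\bt}(s)=\sum_{\bt'+\bt''=\bt}O^?_{i,\bt'}(s)\,O^?_{i,\bt''}(s),
\end{equation}
where the two factors are formed for $R'$ and $R''$, and where $\bt'$ and $\bt''$ each have constant parity.

\begin{thm}\label{thm:transfer}
The function $\kappa'\otimes1$ is a transfer of $\kappa\otimes1$. For $i\in\{1,r\}$, the values $O_i^\Z(0)$ and $O_i^\Y(0)$ are the numbers of $R$-stable self-dual chains of type $\bt$ with $u\in L_i$, respectively $u\in L_i^\vee$.
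\end{thm}
\begin{proof}
By local constancy, we may assume that $x$ is separable. The second statement follows from the first by \eqref{eq:kappa}, Proposition \ref{prop:analytic}\,(1) and duality.

\emph{Step 1: The case $r=1$.} We follow \cite{BP} and use induction on $n$, the case $n=0$ being trivial. Let $D^\Z,D^\Y\in\mc O(W)$ be the differences between the two sides. By \eqref{eq:descentO} and induction, $D^\Z$ is supported on $(u,u)\in\pi O$. By duality, $D^\Y$ is supported on $(u,u)\in O$. Since $D^\Y$ is a non-zero multiple of $\wh{D^\Z}$, Lemma \ref{lem:uncertainty} with $a=\pi^{-1}$ shows that both vanish.

\emph{Step 2: Two operations.} Let $\mc P$ be the space of pairs $(f,f')$ of invariant functions on the two forms of $\mathfrak g$ such that $f'\otimes1$ is a transfer of $f\otimes1$. Decompose a vertex lattice along the local factors of $R$. The types of the summands determine the characteristic polynomial of $x$ on $\ov L$, and likewise on $\ov M$. So Step 1 shows that $(m,m)\in\mc P$ for each function $m$ on $\mathfrak c(k)$.

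Let $\Pi f$ be obtained by restricting the finite Fourier transform of $f$ to the nilpotent cone and transforming back. We claim that $\Pi$ preserves $\mc P$. By \cite[Theorem 4.17]{Zh14}, the $p$-adic Fourier transform in the variable $x$ preserves matching of Schwartz functions, up to non-zero constants that depend only on the hermitian space. Multiplication by a locally constant function of the characteristic polynomial preserves matching as well.

The Fourier transform of the inflation of $f$ is supported on the elements $\pi^{-1}y$ with $yL^\vee\subseteq L$. There it is a multiple of the finite Fourier transform of $f$ at $y|_{\ov L}$. Such a $y$ is topologically nilpotent if and only if $y|_{\ov L}$ is nilpotent. The same holds for $f'$, with $yM'\subseteq M$. This proves the claim.

\emph{Step 3: Separation of the classes $w$.} Over $\ov k$, the variety $\mathfrak g\times_{\mathfrak c}\mathfrak t$ has a small resolution by a subbundle of the trivial bundle $\mathfrak g\times\mathfrak t$ over the flag variety. This subbundle is its own orthogonal complement for $\tr(\xi\xi')-\tr(tt')$. Hence the intersection complex is geometrically isomorphic to its Fourier--Deligne transform. It is geometrically simple, so $K_w$ is an eigenfunction of the Fourier transform. Therefore $\Pi R_w(\phi)=\mu_w(\phi)R_w(1)$, where $\mu_w$ is the mean value on $\mathfrak t_w(k)$.

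By \eqref{eq:springer}, $m=\sum_wz_w^{-1}R_w(m)$. Step 2 now shows that
\[
\sum_wz_w^{-1}\mu_w(m)\,(R_w(1),R_w(1))\in\mc P
\]
for all $m$. The linear forms $m\mapsto\mu_w(m)$ are linearly independent. Indeed, in the monoid algebra of monic polynomials, $\mu_w$ is the product over the cycles of $w$ of the elements $p_j=q^{-j}\sum_{t\in\mathbb F_{q^j}}[\mathrm{char}(t)]$. The $p_j$ are algebraically independent, because $p_j$ involves an irreducible polynomial of degree $j$ and $p_1,\dots,p_{j-1}$ do not. So each pair $(R_w(1),R_w(1))$ lies in $\mc P$, and hence so does $(\kappa,\kappa')$.
\end{proof}

\section{A vanishing theorem}\label{s:van}

In this section, $\N=\N^{(b)}(\V)$ is of vertex level, and $m=\dim\V\geq\max(b,1)$.

\subsection{Spaces of homomorphisms modulo $\pi$}
Put $X^-=\pi X^\vee$, so that $X^-\to X$ is an isogeny. Let $\R_1=\R(\E,X^-)$. Duality is a conjugate-linear involution of $\R(X,X^-)$. Let $\R_2$ be its fixed part. It is a direct factor because $F/F_0$ is unramified. So it is formally smooth over $\N$, with tangent bundle $\Hom(\Fil(X)_1,\omega_{X^-})$. Put
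\[
\cH=\ker(\R_1\to\R(\E,X)),\qquad\K=\ker(\R_2\to\R(X,X)).
\]
Then $s_u^{-1}(\cH)=\Z(u):=\Z_X(u)$ and $s_x^{-1}(\K)=\Z(x)$. Both groups are killed by $\pi$, so they are closed in $\Hom(\E[\pi],X^-[\pi])$ and $\Hom(X[\pi],X^-[\pi])$. Over a point of $\N(O_C)$ with lattice $L$, their $O_C$-points form subsets of $\ov L$ and $\mathrm{Herm}(\ov L)$.

Let $\ov\cH$ parametrize the $(\V\oplus Fe)$-modules $Y$ with isogenies $X^-\times\pi\E\to Y\to X\times\E$, the first of degree $q^2$. It is projective over $\N$, and $\cH$ is the open part where $0\to X^-\to Y\to\E\to0$ is exact. Its generic fiber is finite \'etale over that of $\N$, and its points are the lines in $\ov L\oplus k_Fe$. If $v+e$ lifts to $Y$, then $Y\to\E$ is split with kernel $X^-$. Thus
\begin{equation}\label{eq:section}
\Z_Y(v+e)\ \text{is contained in $\cH$, and is the restriction of the Cartier divisor }s_v\subset\R_1 .
\end{equation}
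In the same way, dropping the exactness condition embeds $\R_2$ as an open subspace of a formal scheme $\ov\R_2$. The groups between $X^-\times\pi X$ and $X\times X$ form a closed subspace $\ov\K\subset\ov\R_2$. It is projective over $\N$, has finite \'etale generic fiber, and contains $\K$ as an open subspace.

Coherent sheaves on an open formal subscheme need not extend, so we keep track of extensions. Consider products of the spaces $\K$ and $\cH$ over a base that is proper over $\N$. A coherent sheaf or closed subspace is \emph{algebraic} if it extends to the above compactification, equivariantly when a group acts. A morphism is algebraic if its graph is.

Morphisms defined by composing and adding homomorphisms of finite flat group schemes are algebraic. Indeed, over an affine open $\Spf A$ of the base, all compactifications algebraize by formal GAGA, and we may take the closure of the graph over $\mathrm{Spec}\,A$. These closures glue by flat base change. Pull back to the closure of the graph and push forward. This shows that algebraic sheaves are preserved by pullback along an algebraic morphism, and by taking Koszul homology for the pullback of a pseudo-divisor on $\ov\cH$.

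\subsection{Systems}
The generic fiber of $\K|_{\Z(u)}$ is smooth, so a coherent sheaf has a rank at each $O_C$-point.

\begin{defn}
A \emph{system} of rank $m$ consists of a function $\Phi$, a transfer $\Phi'$ of $\Phi$, and a class $\beta_u$ for each $0\neq u\in\V$. Here $\beta_u$ is a complex linear combination of algebraic coherent sheaves on $\K|_{\Z(u)}$ that are equivariant for the stabilizer of $u$ in $\mathrm U(\V)$. We require that its rank at each $O_C$-point $\xi$ is $\Phi(\xi,\ov u)$. The \emph{defect} of the system is the function
\[
D(x,u)=\chi(\mathbb Ls_x^*\beta_u)+\partial O(\Phi')(x,u)
\]
of regular $(x,u)$, where $s_x$ is viewed as a section of $\R_2$.
\end{defn}

Call $x$ \emph{primary} if its characteristic polynomial is integral and reduces to a power of an irreducible polynomial.

\begin{thm}\label{thm:vanishing}
Let $D$ be the defect of a system. Assume the following for every separable $x$.
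\begin{enumerate}
\item The function $D(x,\cdot)$ lies in $\mc O(\V)$, and its Fourier transform is supported on $(u,u)\in O$.
\item $D(x,\cdot)=0$ unless $x$ is primary.
\end{enumerate}
Then $D(x,\cdot)=0$ for every separable $x$.
\end{thm}
\begin{proof}
Consider a counterexample of minimal rank $m$. We construct one of smaller rank.

\medskip\noindent\textbf{Step 1.} \emph{Choice of descent.} If $D(x,u)\neq0$, then $\Lambda=O_F[x]u$ is an integral lattice. Let $l(x,u)$ be the rank of the form on $\Lambda/\pi\Lambda$. Choose $(x,u)$ with $x$ separable, $D(x,u)\neq0$ and $l=l(x,u)$ maximal. Lemma \ref{lem:uncertainty} with $a=\pi^{-1}$ shows that $l\geq1$.

The quotient of $\Lambda/\pi\Lambda$ by its radical is cyclic under $x$. So $u,\dots,x^{l-1}u$ span a unimodular lattice $U$, and $x$ has the form \eqref{eq:descent}. We may perturb $u$ so that $x^\flat$ is separable too. Indeed, this is a Zariski open condition on $u$. It is non-empty, as one sees over $\ov F$ by letting $u$ approach a sum of $l$ eigenspaces of $x$.

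From now on, fix $U$, $x_0$ and $u$, and let $(x^\flat,v)$ vary. Put $D^\flat(x^\flat,v)=D(x,u)$. The locus where $U$ lifts is $\N^\flat=\N^{(b)}(\V^\flat)$, and $X=(U\otimes\E)\times X^\flat$ on it. If $m-l<b$, then $\N^\flat$ and the lattice sum are both empty. If $m=l$, then $\V$ is split and $b$ is odd, so again $m-l<b$. Hence $m-l\geq\max(b,1)$.

Restricting $\Phi$ and $\Phi'$ along \eqref{eq:descent} gives a function $\Phi^\flat$ with a transfer $\Phi'^\flat$, and $O(\Phi',s)(x,u)=O(\Phi'^\flat,s)(x^\flat,v)$.

\medskip\noindent\textbf{Step 2.} \emph{Descent of the class.} We construct an algebraic $\mathrm U(\V^\flat)$-equivariant class $\alpha$ on $\K^\flat\times_{\N^\flat}\cH^\flat$, of rank $\Phi^\flat$ at all $O_C$-points, such that
\begin{equation}\label{eq:alpha}
\chi(\mathbb Ls_x^*\beta_u)=\chi\big(\mathbb L(s_{x^\flat},s_v)^*\alpha\big).
\end{equation}
Let $\N_j=\Z(u)\cap\dots\cap\Z(x_0^ju)$. Over $\N_j$, pullback along $x_0^ju$ defines a map $\mathrm{ev}_j:\R_2\to\R_1$, which restricts to an algebraic map $\K\to\cH$. Put $P_0=\R_2|_{\N_0}$ and, for $j<l-1$,
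\[
P_j'=P_j\cap\mathrm{ev}_j^{-1}(s_{x_0^{j+1}u}),\qquad P_{j+1}=P_j'|_{\N_{j+1}} .
\]
The section $s_x$ factors through all these spaces. Along $\N^\flat$, the bundle $U\otimes\Fil\E$ is a direct summand of $\Fil(X)_1$. So near $\N^\flat$, the spaces $P_j$ and $P_j'$ are formally smooth over $\N_j$, and $P_j'$ is a Cartier divisor in $P_j$.

Put $\beta^0=\beta_u$ and $\beta^{j+1}=\beta^j\otimes\mathrm{ev}_j^*[\Z_Y(x_0^{j+1}u+e)]$. By \eqref{eq:section}, $\beta^{j+1}$ is an algebraic class on $\K\cap P_j'$. On this space, $s_{x_0^{j+1}u}$ lies in $\cH$, so $\K\cap P_j'=\K\cap P_{j+1}$. The support of $\mathbb Ls_x^*\beta_u$ lies over $\N^\flat$. Hence $\chi(\mathbb Ls_x^*\beta^j)$, computed for $s_x$ as a section of $P_j$, is independent of $j$. On generic fibers, each step is a derived restriction to a smooth divisor, which preserves ranks.

Finally, $\N_{l-1}=\N^\flat$, and the splitting of $X$ gives
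\[
P_{l-1}=s_{x_0}+\R_2^\flat\times\R_1^\flat\times(F_0/\pi O)\cdot s_{(\cdot,u^*)u^*} .
\]
Let $\alpha$ be the restriction of $\beta^{l-1}$ to the component of $0\in F_0/\pi O$. This proves \eqref{eq:alpha}. The same computation applies to $x'=x+\pi(\cdot,u^*)u^*$, which has the same section over $\N^\flat$ and the same lattice sum as $x$. So
\begin{equation}\label{eq:shift}
D(x',u)=D(x,u).
\end{equation}

\medskip\noindent\textbf{Step 3.} \emph{The Fourier transform of $D^\flat$ is a defect.} Extend $\alpha$ to $\ov\K^\flat\times\ov\cH^\flat$. The pairs $(\xi,\ov v)\in\mathrm{Herm}(\ov L)\times\ov L$ form an open and closed part of the generic fiber, where $\ov v$ corresponds to the line through $\ov v+e$. On this part, $\Phi^\flat-\mathrm{rk}(\alpha)$ is locally constant, takes finitely many values, and vanishes at the $O_C$-points of $\K^\flat\times\cH^\flat$. The flat closures of its non-zero level sets therefore do not meet $\K^\flat\times\cH^\flat$. Adding multiples of their structure sheaves to $\alpha$, we arrange that $\mathrm{rk}(\alpha)=\Phi^\flat$ at all $(\xi,\ov v)$. This does not affect \eqref{eq:alpha}.

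Let $\mathrm{pr}:\K^\flat\times\ov\cH^\flat\to\K^\flat$ be the projection. For $0\neq u'\in\V^\flat$, put
\[
\beta^\flat_{u'}=\sum_{c\in\pi^{-1}O_F/O_F}\psi(-\tr c)\ R\mathrm{pr}_*\big(\alpha\otimes\theta_Y\otimes[\Z_{Y^\vee}(\pi^{-1}u'+ce)]\big).
\]
We have isogenies $X^{\flat\vee}\times\E\to Y^\vee\to\pi^{-1}X^\flat\times\pi^{-1}\E$. So the divisor in this formula depends only on $c$ modulo $O_F$, is empty for $c\notin\pi^{-1}O_F$, and lies over $\Z(u')$. Thus $\beta^\flat_{u'}$ is an algebraic equivariant class on $\K^\flat|_{\Z(u')}$.

Over an $O_C$-point of $\Z(u')$, the line through $\ov v+e$ lies on the divisor exactly when $c\equiv-\pi^{-1}(u',v)$. For a line in $\ov L$, the condition does not involve $c$, and the sum over $c$ is zero. So the rank of $\beta^\flat_{u'}$ is
\[
\Psi(\xi,\ov u')=\sum_{\ov v\in\ov L}\Phi^\flat(\xi,\ov v)\,\psi\big(\pi^{-1}\tr(u',v)\big).
\]
Let $c_0=\vol(Y)=\vol(\pi L^\vee)$. Define $\Psi'$ by
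\[
c_0\Psi'(x^\flat,u_1,u_2)=(-1)^{b+m-l}\,\wh{\Phi'^\flat}(x^\flat,\pi^{-1}u_1,\pi^{-1}u_2).
\]
It is inflated from $\End(\ov M)\times\ov M\times\ov M^*$, and it is a transfer of $\Psi$ by Proposition \ref{prop:analytic}\,(1). Hence $(\Psi,\Psi',\beta^\flat)$ is a system of rank $m-l$. Let $D^\sharp$ be its defect.

Let $x^\flat$ be separable. Apply Theorem \ref{thm:duality} to $S=\ov\cH^\flat|_{\Z(x^\flat)}$ and $\mc F=\mathbb Ls_{x^\flat}^*\alpha$. We obtain a periodic dual pair $(G,G^\vee)$ on $\V^\flat\oplus Fe$. Then
\[
G(\,\cdot+e),\qquad\int_FG^\vee(\,\cdot+ce)\,\psi(-\tr c)\,dc
\]
is a periodic dual pair on $\V^\flat$. By Lemma \ref{lem:fixed}, its singular parts are given by $\Orb(\Phi^\flat)$. Its first member is \eqref{eq:alpha}, by \eqref{eq:section}. The value of its second member at $\pi^{-1}u'$ is $c_0\chi(\mathbb Ls_{x^\flat}^*\beta^\flat_{u'})$. As $\gamma(\V^\flat)=-(-1)^b$, Proposition \ref{prop:analytic}\,(2) gives
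\begin{equation}\label{eq:sharp}
D^\flat(x^\flat,\cdot)\in\mc O(\V^\flat),\qquad\wh{D^\flat}(x^\flat,\pi^{-1}u')=-c_0D^\sharp(x^\flat,u').
\end{equation}
In particular, $D^\sharp(x^\flat,\cdot)\neq0$ for some separable $x^\flat$.

\medskip\noindent\textbf{Step 4.} \emph{The new system satisfies (1) and (2).} By \eqref{eq:sharp}, we must show the following: if $x^\flat$ is separable and $D^\flat(x^\flat,v)\neq0$, then $x^\flat$ is primary and $(v,v)\in\pi^2O$.

Let $p_x$, $p_{x'}$, $p_0$ and $p^\flat$ be the characteristic polynomials of $x$, $x'$, $x_0$ and $x^\flat$, in a variable $y$. Write
\[
((y-x_0)^{-1}u^*,u^*)=J/p_0,\qquad((y-x^\flat)^{-1}v,v)=J_v/p^\flat .
\]
The polynomial $J$ is prime to $p_0$ modulo $\pi$, because $u^*$ is cyclic for $x_0$ modulo $\pi$. The polynomial $J_v$ has degree $<m-l$, and its coefficient of $y^{m-l-1}$ is $(v,v)$. We have
\begin{equation}\label{eq:charpoly}
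p_x=p_0p^\flat-JJ_v,\qquad p_{x'}=p_x-\pi Jp^\flat .
\end{equation}
Since $p^\flat$ is separable and $J$ is prime to $p_0$, both polynomials are separable for generic $v$. By local constancy, we may assume that they are.

By \eqref{eq:shift}, $D(x,u)=D(x',u)\neq0$. Since $l$ is maximal, $l(x,u)=l$. So the radical of $\Lambda/\pi\Lambda$ is the orthogonal complement of $U$, and $p_x\equiv p_0p^\flat$ modulo $\pi$. By (2), $p_x\equiv\fp^{d}$ and $p_0\equiv\fp^h$ for an irreducible $\fp\in k[y]$ and integers $d>h\geq1$. Thus $x^\flat$ is primary.

Suppose that $D(x,u'')\neq0$. Then $l(x,u'')\leq l$, so the minimal polynomial of $x$ on the corresponding non-degenerate quotient divides $\fp^h$. Hence $(p_0(x)u'',u'')\in\pi O$. By (1) and Lemma \ref{lem:uncertainty}, $\pi^{-1}p_0(x)$ is integral. The same argument shows that $\pi^{-1}p_0(x')$ is integral.

Let $\zeta\in\breve O$ lift a root of $\fp$, and let $\nu$ be the Gauss valuation with $\nu(y-\zeta)=1/h$. The integrality just proved says that every root $y_0$ of $p_x$ or $p_{x'}$ in the residue class of $\zeta$ satisfies $\val(y_0-\zeta)\geq1/h$. So $\nu(p_x)=\nu(p_{x'})=d/h$. Moreover, $\nu(J)=0$ and $\nu(p_0)\geq1$. The two equations \eqref{eq:charpoly} now give first $\nu(p^\flat)\geq d/h-1$, and then $\nu(J_v)\geq d/h$.

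Write $J_v=\pi^jJ_1$ with $J_1\in O[y]$ non-zero modulo $\pi$. As $\deg J_1<(d-h)\deg\fp$, we have $\nu(J_1)<(d-h)/h$. Therefore $j\geq2$, and $(v,v)\in\pi^2O$.

So $D^\sharp$ is a counterexample of rank $m-l<m$, which is a contradiction.
\end{proof}

\section{Arithmetic transfer for parahoric level}\label{s:AT}

\subsection{Statement}
Let $\bt$ and $\V$ be as in \S\ref{s:RZ}. Let $(g,u)\in\mathrm U(\V)\times\V$ be regular semi-simple, which means that $u$ is cyclic for $g$. Put
\[
\Int_i^\Z(g,u)=\chi\big(\mathrm{CM}^{\mathbb L}(g)\otimes^{\mathbb L}\mc O_{\Z_i(u)}\big),\qquad\Int_i^\Y(g,u)=\chi\big(\mathrm{CM}^{\mathbb L}(g)\otimes^{\mathbb L}\mc O_{\Y_i(u)}\big).
\]
On either intersection, $O_F[g]u\otimes\E\to X_1^\vee$ is an isogeny. So the intersection is projective. Its generic fiber is empty because the two signatures differ, and the numbers are finite.

Let $S_n(F_0)=\{\gamma\in\mathrm{GL}_n(F)\mid\gamma\ov\gamma=1\}$. Fix lattices $L_0=O^n\subseteq L_0^\vee\subseteq\pi^{-1}L_0$ with $[L_0^\vee:L_0]=t_i$. Define
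\[
\kappa_i(\gamma)=\sum\varepsilon(M_\bullet),
\]
where the sum is over the chains of type $\bt$ with $(M_i,M_i')=(L_0,L_0^\vee)$ for which $M_\bullet\otimes O_F$ is $\gamma$-stable. Our test functions on $S_n(F_0)\times V_0\times V_0^*$ are
\[
f_i^\Z=\kappa_i\otimes1_{L_0}\otimes1_{(L_0^\vee)^*},\qquad f_i^\Y=\kappa_i\otimes1_{L_0^\vee}\otimes1_{L_0^*} .
\]
For $r=1$, they are the functions $f_L$ and $f_{L^\vee}$ of \cite[\S9.2]{LMZ}. With $\eta=(-1)^{\val}$, put
\[
\Orb((\gamma,u_1,u_2),f,s)=\eta\big(\det(\gamma^ju_1)_{j=0}^{n-1}\big)\int_{\mathrm{GL}(V_0)}f(h^{-1}\gamma h,h^{-1}u_1,u_2h)\,\eta(\det h)|\det h|^s\,dh .
\]
The stabilizer of $(L_0,L_0^\vee)$ has volume $1$, and $\partial\!\Orb$ is the derivative at $s=0$. We say that $(\gamma,u_1,u_2)$ matches $(g,u)$ if $\gamma$ and $g$ have the same characteristic polynomial and $u_2\gamma^ju_1=(g^ju,u)$ for all $j$.

\begin{thm}\label{thm:main}
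Let $F/F_0$ be any unramified quadratic extension of $p$-adic fields, let $\bt$ be any type, and let $i\in\{1,r\}$. If $(\gamma,u_1,u_2)$ matches a regular semi-simple $(g,u)\in\mathrm U(\V)\times\V$, then the orbital integrals of $f_i^\Z$ and $f_i^\Y$ vanish at $s=0$, and
\begin{align*}
\partial\!\Orb((\gamma,u_1,u_2),f_i^\Z)&=-\Int_i^\Z(g,u)\log q,\\
\partial\!\Orb((\gamma,u_1,u_2),f_i^\Y)&=-(-1)^{t_i}\Int_i^\Y(g,u)\log q .
\end{align*}
\end{thm}

\subsection{Proof of Theorem \ref{thm:main}}
Everything vanishes unless $g$ is integral, so we assume that it is. Let $R$ be the ring of self-adjoint elements of $O_F[g]$. Matching identifies it with $O_F[\gamma]\cap\End(V_0)$, and $R\otimes O_F=O_F[g]$. Define $O_i^?(s)$ by \eqref{eq:sums} for this $R$. Up to integral powers of $q^s$, the two orbital integrals are $O_i^\Z(s)$ and $(-1)^{t_i}O_i^\Y(s)$.

Each local factor of $R/\pi$ is a principal ideal ring, because this holds after extension to $k_F$. So each local factor of $R$ has the form $O[x]$. By \eqref{eq:product}, Theorem \ref{thm:transfer} therefore holds for $R$. In particular, $O_i^?(0)=0$ on $\V$. It remains to show that
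\[
D_i^?:=\Int_i^?+\partial O_i^?
\]
vanishes. Define $\Int_i^?(x,u)$ and $D_i^?(x,u)$ in the same way for regular $(x,u)$, using $\mathrm{CM}^{\mathbb L}(x)$ and $R=O[x]$. We prove the vanishing in both versions, for all $\bt$, by induction on $n$.

\medskip\noindent\textbf{Step 1.} \emph{The case where $R$ is not local.} Let $R=R'\times R''$, and decompose $\V=\V'\oplus\V''$ and $u=u'+u''$ accordingly. On the intersection, the chain $X_\bullet$ is a product of two chains. One of them has trivial $\Lie_1$, and so has the form $L_\bullet\otimes\E$.

Hence the intersection is a disjoint union of intersections in spaces $\N'=\N^{\bt'}(\V')$, and of those with the two factors interchanged. The former are indexed by the $R''$-stable self-dual chains $L_\bullet\subset\V''$ of type $\bt-\bt'$ with $u''\in L_i$, respectively $u''\in L_i^\vee$.

Both $\N'$ and $\N^\bt$ are formally smooth over $\mc A$. So, formally along $\N'$, the space $\N^\bt$ is locally the product of $\N'$ with a formal disc. Let $\mc C'$ be the conormal bundle of $\N'$, and let $I$ and $I'$ be the ideals of the intersection in $\N^\bt$ and $\N'$. Then $\mathrm{gr}_I$ has a filtration with graded pieces $\mathrm{gr}_{I'}\otimes\mathrm{Sym}\,\mc C'$, and $[\mc T]=[\mc T']+[\mc C'^\vee]$. By Lemma \ref{lem:cone}, each piece contributes its intersection number in $\N'$. Comparing with the derivative of \eqref{eq:product}, we get $D_i^?=0$ from Theorem \ref{thm:transfer} and induction.

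\medskip\noindent\textbf{Step 2.} \emph{Reduction to separable $x$.} By Lemmas \ref{lem:logsmooth}, \ref{lem:Rt} and \ref{lem:cone}, the number $\Int_i^?$ depends only on the intersection as a closed subscheme of $\N^\bt$, and is given by the same formula in both versions. If $R$ is local, write $R=O[x]$. Then $(g,u)$ and $(x,u)$ define the same subscheme and the same lattice sum.

Next, let $\Lambda=O_F[x]u$. A small change of $x$ does not change $\Lambda$. On the locus where $\Lambda$ lifts to $X_1^\vee$, every sufficiently small endomorphism of $\V$ lifts to all $X_j$ and factors through a power of $\E$. It then acts as zero on all $\omega_j$. So the intersection, and hence $D_i^?(x,u)$, is locally constant in $x$.

By duality, it now suffices to prove $D_r^\Z=D_r^\Y=0$ for separable $x$. Put $b=t_r$ and $\N=\N^{(b)}(\V)$.

\medskip\noindent\textbf{Step 3.} \emph{Fourier duality.} Let $S\subset\N^\bt$ be the locus on which $\mathrm{CM}^{\mathbb L}(x)$ lives. It is proper over $\Z(x)$. By Lemma \ref{lem:fixed}, its generic points are the $x$-stable self-dual chains in the spaces $\V^{(i)}$, each with multiplicity one.

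The formal scheme $S$ is $\pi$-adic and its flat part is locally finite over $\breve O$. So, for small $\Gamma$, the quotient $S/\Gamma$ is the completion of a proper $\breve O$-scheme. By Lemma \ref{lem:cone}, $\mathrm{CM}^{\mathbb L}(x)$ is the intersection of the normal cone of $S$, of dimension $n$, with the zero section of a bundle of rank $n-1$. Its class is therefore represented in dimension $\leq1$, see \cite[\S18.3 and \S20.1]{Fu}.

Apply Theorem \ref{thm:duality} with $Y=X_r$. By Theorem \ref{thm:transfer}, the singular parts are given by $O_r^\Z(0)$. Proposition \ref{prop:analytic} and \eqref{eq:kappa} then give
\begin{equation}\label{eq:FD}
D_r^\Z(x,\cdot)\in\mc O(\V),\qquad\wh{D_r^\Z}=-q^{-b}D_r^\Y .
\end{equation}

\medskip\noindent\textbf{Step 4.} \emph{Support.} Suppose that $(u,u)$ is a unit. Then $\Z_1(u)=\N^\bt(\V^\flat)$, where $\V^\flat=u^\perp$. Both terms of $D_1^\Z(x,u)$ vanish if this space is empty or if $(xu,u)\notin O$. Otherwise, $x$ has the form \eqref{eq:descent} with $l=1$.

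The intersection for $(x,u)$ and $\Z_1$ is then the same subscheme of $\N^\bt(\V^\flat)$ as the one for $(x^\flat,v)$ and $\Z_1$. Moreover, $[\mc T]=[\mc T^\flat]+[\omega_1]$ on $\N^\bt(\V^\flat)$. Lemma \ref{lem:cone}, \eqref{eq:descentO} and induction give $D_1^\Z(x,u)=0$.

By duality, $D_r^\Y(x,u)=0$ if $\val(u,u)=-1$. It vanishes trivially if $\val(u,u)<-1$. So $D_r^\Y(x,\cdot)$ is supported on $(u,u)\in O$. Together with \eqref{eq:FD} and Step 1, this shows that $D_r^\Z$ satisfies conditions (1) and (2) of Theorem \ref{thm:vanishing}.

\medskip\noindent\textbf{Step 5.} \emph{$D_r^\Z$ is the defect of a system.} Let $X=X_r$. One period of the chain $X_\bullet$ consists of groups with isogenies $X^-\to X_j\to X$. Given an extension $Z$ in $\R_2$, pull back along $X_j\to X$ and push out along $X^-\to X_j$. This gives a periodic self-dual chain $Z_\bullet$.

A local splitting of $\Lie(Z)_1$ induces compatible splittings of all $\Lie(Z_j)_1$. Changing it by a map $\omega_X\to\omega_{X^-}$ changes all of them by the same scalar. We obtain an equivariant map
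\[
\R_2\times_\N\N^\bt\longrightarrow\R_\bt
\]
that takes $s_x$ to $s_x$. Let $\K_\bt\subset\K\times_\N\N^\bt$ be the preimage of the zero section, and let $\beta$ be the class of its derived pullback. Then $\mathbb Ls_x^*\beta=\mathrm{CM}^{\mathbb L}(x)$.

We check that $\beta$ is algebraic. The subspace $\K_\bt$ is defined by two conditions. The first is the vanishing of the composites $X_j[\pi]\to X[\pi]\to X^-[\pi]\to X_j[\pi]$. The second compares the maps that the resulting splittings induce on Lie algebras. These are maps between the Lie algebras of groups isogenous to $X\times X$ by isogenies of bounded degree. Such groups are parametrized by projective formal schemes, over which their Lie algebras algebraize. So $\K_\bt$ has a closure in $\ov\K\times_\N\N^\bt$.

Let $I$ be the ideal of this closure in $\ov\R_2\times_\N\N^\bt$. By Lemma \ref{lem:cone}, $\beta$ is a finite combination of restrictions of sheaves $\bigwedge^i\mc T^\vee\otimes I^j/I^{j+1}$. Hence it is algebraic.

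Let $\beta_u$ be the pushforward of $\beta$ to $\K$, multiplied by $[\Z(u)]$. The map to $\R_\bt$ is \'etale on generic fibers. The $O_C$-points of $\K_\bt$ over $\xi\in\K(O_C)$ are the $\xi$-stable flags. So $\beta_u$ has rank $\kappa(\xi)$. By Theorem \ref{thm:transfer}, $(\kappa\otimes1,\kappa'\otimes1,(\beta_u))$ is a system, and its defect is $D_r^\Z$ by proper base change.

Theorem \ref{thm:vanishing} now gives $D_r^\Z=0$, and \eqref{eq:FD} gives $D_r^\Y=0$. This completes the induction. \qed

\end{document}
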